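\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\mass}{\mathrm{mass}}
\newcommand{\Em}{\mathrm{Em}}
\newcommand{\Sec}{\mathrm{Sec}}
\newcommand{\DD}{\mathcal D}

\begin{document}
\title{Obvious Strategyproofness with Submodular Bidders:\\ No Constant Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An auction can only be expected to perform well if its participants understand how they should bid. Obvious strategyproofness (OSP) formalizes this requirement for bidders who cannot reason contingently. In combinatorial auctions, deterministic OSP mechanisms have no useful welfare guarantee, whereas randomized ones give a constant approximation for additive and for unit-demand bidders. Ron and Schoepflin asked whether a constant is also possible for submodular or subadditive bidders. We show that it is not, even for submodular bidders and with unlimited computation and communication. As in their question, mechanisms are individually rational and make no payments to bidders.

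We follow the approach that relates OSP to greedy algorithms in binary allocation problems: first determine which queries a mechanism can ask, and then attack the resulting class of algorithms. Here that class consists of algorithms that offer a menu to one bidder at a time. We construct submodular bidders against whom every such algorithm fails. The construction also rules out constant-competitive universally truthful auctions for submodular bidders in the secretary model, and in the prophet model with a constant number of samples.
\end{abstract}

\section{Introduction}
Allocating goods among selfish bidders is a basic problem of mechanism design. Each bidder has a private value for every bundle, and the designer wants to maximize the social welfare, that is, the total value of the allocation. The most studied case is that of \emph{submodular} bidders, for whom an item is worth less when added to a larger bundle. If computation is free, then the VCG mechanism is both optimal and strategyproof.

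Strategyproofness, however, relies on bidders being able to compare their strategies separately for each behavior of the others. Li \cite{Li} introduced \emph{obvious strategyproofness} (OSP) to dispense with this skill. Whenever a bidder moves, the worst that can follow from honesty must be at least as good as the best that can follow from a deviation. With $n$ bidders and $m$ items, deterministic OSP mechanisms cannot beat the ratio $\min\{n,m\}$, even for additive bidders \cite{Ron}. Randomization helps a great deal. Ron and Schoepflin \cite{RS} obtain ratio $4$ for additive bidders and $e$ for unit-demand bidders, and the sequential mechanism of Rubinstein and Singla \cite{RuS} has ratio $O(\log\log m)$ for a class containing all submodular bidders. The best lower bound that we know of is $8/7$ \cite{RS}. This leaves the following question, which is posed in \cite{RS}.

\begin{quote}
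\emph{Is there a randomized OSP mechanism with a constant approximation guarantee for submodular, or even subadditive, bidders?}
\end{quote}

Three obstacles stand in the way of a negative answer. Firstly, an OSP mechanism may interleave queries to many bidders and price bundles arbitrarily. Secondly, it may sacrifice half of the bidders and read their valuations in full, so arguments that count queries or bits do not apply. Thirdly, it is not enough to show that bidders are served one at a time. Without incentives, serving them in random order gives ratio $e$ \cite{KRTV}.

\paragraph*{Our contributions.}
We answer the question in the negative (Theorem~\ref{thm:main}).

\begin{quote}
\emph{No randomized OSP mechanism has a constant approximation guarantee for submodular bidders.}
\end{quote}

\noindent The same then holds for the larger classes of XOS and subadditive bidders.

Our starting point is the work of Ferraioli, Penna and Ventre \cite{FPV} on binary allocation problems. They show that, until an agent becomes \emph{revealable}, a query can only split off types whose outcome is decided. OSP mechanisms are therefore greedy algorithms, and lower bounds can be proved against those. We carry this idea to submodular valuations. Apart from a choice among boundedly many price ranges, only one answer to a query leaves a bidder's utility undecided. Hence every OSP mechanism behaves, up to an arbitrarily small error, like a greedy algorithm that picks a bidder, offers her a menu, and only then learns her valuation (Theorem~\ref{thm:menus}). Pycia and Troyan \cite{PT} give a related description in terms of clinching and passing, for settings without money.

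Most of the work goes into defeating these algorithms. To keep an item for the bidder who values it most, a menu must use information obtained from earlier bidders. In our instance, doing so leaves a statistical trace in the bundle that is sold. The valuations react to this trace, and in this way each source of information soon becomes useless.

Several ingredients come from other lower bounds. Fingerprints are combined with one-time pads in adaptive data analysis \cite{HU,SU}. Sets are hidden inside submodular functions in \cite{MSV}, and a menu is compared across many scales of a hidden set in \cite{DV}. Sequences whose values say little about their rank are familiar from the game of googol, see, e.g., \cite{GST}.

One caveat is that the result is qualitative. Our instances are enormous, and we do not determine how the optimal ratio grows with $n$ or $m$. Consequences for online auctions are in Section~\ref{sec:online}, and more related work is discussed in Appendix~\ref{apx:rel}.

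\section{Preliminaries and Notation}
There are $n$ bidders and a set $M$ of $m$ items. The \emph{type} of bidder $i$ is a monotone submodular function $v_i\colon2^M\to\mathbb R_{\ge0}$ with $v_i(\emptyset)=0$, and her domain contains all such functions. An \emph{option} $(S,p)$ is a bundle with a price, and gives her utility $v_i(S)-p$. A \emph{menu} is a set of options. We identify a menu with the function $p(S)$ giving the infimum of the prices of $S$, which is $+\infty$ if $S$ is not offered. A bundle is \emph{$\Gamma$-optimal} for an objective if it maximizes that objective up to an additive $\Gamma$.

\subsection{Extensive-form Mechanisms and Obvious Strategyproofness}
We describe mechanisms by implementation trees, which is without loss of generality \cite{Mac,FPV}. Each internal node queries a bidder, and its children partition the types of that bidder that are compatible with the node. The tree may be infinite, but every profile reaches a leaf. A leaf gives an option to each bidder, and the bundles are disjoint.

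The mechanism is \emph{OSP} if the following holds at every node querying a bidder $i$, for every compatible type $v_i$. The utility of $v_i$ at any leaf below the node that is compatible with $v_i$ is at least her utility at any leaf below a different answer. In particular the mechanism is strategyproof, so $i$ gets her best option from a menu that depends only on $v_{-i}$.

As in \cite{Ron,RS}, all mechanisms are individually rational and have no negative transfers: truthful utilities and prices are nonnegative. A \emph{randomized OSP mechanism} is a distribution over such mechanisms. Its ratio is the supremum, over all profiles, of the optimal welfare divided by its expected welfare.

\subsection{Noise Hides What Does Not Affect Utility}
Our main probabilistic tool says that, whatever the menu, a bidder with noisy values picks a bundle that is nearly uncorrelated with any feature that barely affects her utility.

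\begin{lemma}[Blindness]\label{le:blind}
Let $\mu=n/m$, and let $\Psi\colon2^M\to\mathbb R\cup\{-\infty\}$ be finite somewhere. Let $\xi_j,f_j$, for $j\in M$, be independent. Suppose that $\xi_j$ is uniform on $[0,\rho]$, $\E f_j=0$, $|f_j|\le L$, and $\mu\sum_j\E f_j^2\le W$. For each $\Gamma>0$, with probability $1-e^{-\Omega(m)}$, every $\Gamma$-optimal bundle $S$ for $\Psi(S)+\mu\sum_{j\in S}\xi_j$ satisfies
\[
\mu\sum_{j\in S}f_j\le3\sqrt{\Gamma W/\rho}.
\]
The hidden constant depends only on $n,\rho,L,W,\Gamma$.
\end{lemma}
\begin{proof}
Let $\Phi(y)=\max_S\{\Psi(S)+\mu\sum_{j\in S}y_j\}$, $\lambda=\sqrt{\Gamma\rho/W}$ and $\Delta=\Phi(\xi+\lambda f)-\Phi(\xi)$. A $\Gamma$-optimal $S$ has $\lambda\mu\sum_{j\in S}f_j\le\Delta+\Gamma$.

In each coordinate $\Phi$ is convex with slope in $[0,\mu]$. After averaging over $\xi_j$, its second derivative in that coordinate is thus at most $\mu/\rho$. Adding the terms $\lambda f_j$ one at a time gives $\E\Delta\le\lambda^2W/(2\rho)=\Gamma/2$. Each pair $(\xi_j,f_j)$ affects $\Delta$ by $O(1/m)$. By McDiarmid's inequality, $\Delta\le2\Gamma$ with probability $1-e^{-\Omega(m)}$.
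\end{proof}

\section{The Structure of OSP Mechanisms}
Fix a deterministic OSP mechanism and numbers $\bar V,\zeta>0$. Call a type \emph{bounded} if $v_i(M)\le\bar V$.

\begin{definition}[Unsettled Types]
A bounded type $v_i$ compatible with a node is \emph{$k$-unsettled} there if the following holds. Some leaf below the node gives $i$ an option $(X,p)$ with $k\zeta\le p<(k+1)\zeta$, and for some $v_{-i}$ compatible with the node the truthful utility of $v_i$ is less than $v_i(X)-p-\zeta$.
\end{definition}

Only integers $0\le k\le\bar V/\zeta$ can occur. A type that is $k$-unsettled at a node is also $k$-unsettled at all its ancestors.

\begin{lemma}[Admissible Queries]\label{le:query}
At a node querying $i$, all $k$-unsettled types of $i$ give the same answer.
\end{lemma}
\begin{proof}
Suppose that $v$ and $v'$ answer differently, and are $k$-unsettled because of $(X,p),v_{-i}$ and $(X',p'),v'_{-i}$, respectively. By OSP, the leaf giving $(X,p)$ is below the answer of $v$, and the leaf giving $(X',p')$ is below the answer of $v'$.

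Let $y$ be the zero valuation if $X$ or $X'$ is empty. Otherwise let
\[
y(Y)=2m^2\bar V\left(1-\frac{|X\setminus Y|}{|X|}\cdot\frac{|X'\setminus Y|}{|X'|}\right),
\]
which is monotone and submodular. On the path from the root to our node, consider the first query to $i$ that $y$ answers differently from one of $v,v'$, say $v'$. The profile $(y,v_{-i})$ reaches this query. By OSP, the option $(Y,q)$ that $i$ gets on this profile satisfies $y(Y)-q\ge y(X')-p'$. As $q\ge0$ and $p'\le\bar V$, it follows that $q\le p'$ and that $Y$ contains $X$ or $X'$.

If $Y\supseteq X'$, then OSP at the same query gives $v'$ utility at least $v'(X')-p'$ against $v'_{-i}$. If $Y\supseteq X$, then strategyproofness gives $v$ utility at least $v(X)-p'>v(X)-p-\zeta$ against $v_{-i}$. Both are contradictions.
\end{proof}

\begin{theorem}[Greedy Menus]\label{thm:menus}
There are menus $p_{i,A,\mathbf k}$, for $A\subseteq[n]\setminus\{i\}$ and $\mathbf k\in\{0,\dots,\lfloor\bar V/\zeta\rfloor\}^n$, each depending only on the types of the bidders in $A$, with the following property. For every bounded profile there are a vector $\mathbf k$ and an order of the bidders such that each $i$ gets a $\zeta$-optimal bundle for $v_i-p_{i,A,\mathbf k}$, where $A$ is the set of her predecessors.
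\end{theorem}
\begin{proof}
Say that a bidder \emph{$k$-passes} if she gives the common answer of Lemma~\ref{le:query}, or a fixed arbitrary answer when no type is $k$-unsettled. Consider the path on which the bidders in $A$ are truthful and every other bidder $s$ always $k_s$-passes. The menu $p_{i,A,\mathbf k}$ consists of the options of $i$ in the subtrees that leave this path at her queries, together with her option at the end of the path if it is finite.

Given a profile, choose $k_i$ so that $v_i$ is $k_i$-unsettled at the last node of the play where it is unsettled, if there is one. Order the bidders by the first time they fail to $k_i$-pass, putting last those who never fail. The play follows the path defining the menu of $i$ until she fails to pass, so her option belongs to that menu. By OSP, it is at least as good as every option in a subtree that she declined. If she never fails to pass, we are done. Otherwise she is not unsettled at the node where she first fails. Her utility is then within $\zeta$ of that of every option below this node, which covers the rest of the menu.
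\end{proof}

\section{A Hard Family of Submodular Bidders}
\subsection{Setting the Scene}
We first describe the instance informally. A valuable item has an \emph{owner}, and the optimum gives items to their owners. Other bidders may have a much smaller value for the item. The scale of the values is unknown, so a price alone cannot tell these bidders from the owner. The mechanism therefore needs hints, which it finds in the valuations of earlier bidders.

Hints are locked by secret \emph{tokens}. If a menu relies on a hint, then the bundle sold is correlated with the tokens of that hint. The items form a sequence of markets, and the bidder's values in each market depend on the tokens visible in her bundle from earlier markets. Some tokens certify that bidder $w$ has been seen. Others certify that bidder $s$ was consulted without knowledge of $w$. Together these two \emph{expose} $s$, and the hints of an exposed bidder are too weak to help. Finally, feasibility forces tokens to spread among the bidders, so the mechanism runs out of unexposed bidders.

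Reading tokens amounts to a maximum over exponentially many affine functions, which is not submodular. We make it submodular by letting the bidder choose the function through a few additional items.

\paragraph{Parameters.}
Given $\rho\in(0,1/10)$, choose in turn
\[
1/\rho\ll b\ll1/\delta\ll\ell\ll B\ll1/\tau\ll\theta_1\ll n\ll m_C\ll\dots\ll m_1,
\]
each sufficiently large in terms of the previous ones. Here $C=B^2$, and we put $h=b^3$ and $\varepsilon=B^{-1/2}$. The letter $K$ denotes positive constants depending only on $\rho,b,\delta,\ell,B$. An event holds \emph{whp} if its probability tends to $1$ as the $m_c$ grow, with $n$ fixed.

There are $C$ disjoint markets $M_c$, with $|M_c|=m_c$, grouped into $B$ \emph{blocks} of $B$ consecutive markets. Put $\mu_c=n/m_c$ and $|S|_c=\mu_c|S\cap M_c|$. Each market has $Z=1+\sum_{k=0}^b b^{2(b+1-k)}$ \emph{levels}. Order the pairs $g=(c,z)$ of a market and a level lexicographically. The first pair has value $\theta_1$, and the value after $\theta$ is $\theta^+=\exp(\theta^{24})$. We write $\theta_g$ for the value of $g$, and $\Theta_c$ for the largest value in market $c$.

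\paragraph{Structure of the Tokens.}
Bidder $s$ has a token $P_s$, and a token $A^\beta_{s,w}$ for each block $\beta$ and bidder $w\ne s$. These tokens \emph{belong} to $s$. When we discuss a market of block $\beta$ we omit the superscript, and the \emph{tokens of} a list of bidders are the $P_s$ and $A_{s,w}$ with $s,w$ in the list.

From the viewpoint of bidder $i$, a token has weight $n^{-a}$, where $a$ is the number of its subscripts other than $i$. We write $\wt(D)$ for the total weight of a set $D$.

\paragraph{Structure of the Items.}
A \emph{kind} $\omega$ consists of the following independent data, whose joint law is denoted by $\pi$.
\begin{itemize}[leftmargin=0.45cm,noitemsep]
\item A uniformly random list of $Zh+\ell$ distinct bidders. It gives $h$ \emph{members} to each level, the first $b$ of whom are its \emph{guards}, and it gives $\ell$ \emph{witnesses}. The \emph{crew} of a level is the ordered list of its members followed by the witnesses.
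\item Digits $d_k$, uniform in $\{1,\dots,b^{2(b+1-k)}\}$, for $0\le k\le b$. They define the levels $z_k=d_0+\dots+d_k$ and the \emph{top level} $z_*=z_b+1$.
\item A uniform position in $[b]$. The guard in this position of the top level is the \emph{owner}.
\item For each $k<b$, a bit making $k$ \emph{live} with probability $b^{-3/4}$.
\item A bit, called a \emph{flip}, for each member of level $z_b$ and each set of tokens of its crew. Both are specified by positions in the crew. Flips are set with a probability $1/K$ so small that none is set with probability at least $1-1/b$.
\end{itemize}
In market $c$ let $V(\omega)=\theta_{(c,z_*)}$. Items are generated independently. An item has kind $\omega$ with probability $\pi(\omega)/V(\omega)$. With the remaining probability it is a dummy, which has only a random list of bidders.

An item $j$ that is not a dummy has value $V_j=V(\omega_j)$ and two more attributes. Its \emph{mask} $e_j$ \emph{erases} each token of its list independently, with a probability $1/K$ so small that none is erased with probability at least $1-1/b$. Let $\psi_F$, indexed by sets $F$ of these tokens, be the orthonormal product basis for the law of the mask. Also, for each member $s$ and each pair $g$ in a later market, the item is \emph{audited by $(s,g)$} with probability $\Theta_c^{-5}$. These events are mutually exclusive.

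\paragraph{Structure of the Hints.}
Fix a bidder $s$ and a pair $(c,z)$ of value $\theta$. An \emph{entry} is a pair $(\nu,H)$, where $\nu$ is a crew with $s$ as a member and $H$ is a set of tokens of $\nu$. Its \emph{seal} is
\[
H\cup\{P_s\}\cup\{A_{s,w}: w\text{ is a witness of }\nu\text{ and }P_w\notin H\}.
\]
Given the witnesses, a set of tokens \emph{exposes} $s'$ if it contains both $P_w$ and $A_{s',w}$ for some witness $w$. The entry \emph{lists} an item of $M_c$ if the item has crew $\nu$ at level $z$, its mask erases no token of the seal, and one of the following holds:
\begin{itemize}[leftmargin=0.45cm,noitemsep]
\item $z=z_k$ for a live $k<b$, bidder $s$ is a guard of $\nu$, and $H$ exposes at least $k$ other guards of $\nu$;
\item $z=z_b$ and the flip of $(s,H)$ is set.
\end{itemize}
Let $T$ be the number of possible crews, and let $L=\lceil2m_c/(T\theta^+)\rceil$. Listed items have value at least $\theta^+$, so an entry lists at most $L/2$ items in expectation. Its \emph{message} is the set of listed items, or $\emptyset$ if there are more than $L$. We identify the subsets of $M_c$ of size at most $L$ with the elements of a cyclic group.

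\subsection{The Valuations}
Fix a bidder $i$ and a pair $g=(c,z)$ of value $\theta$. Let $U$ be the set of items of $M_c$ for which $i$ is a member of level $z$ but not the owner. All random choices below are independent unless stated otherwise.

\paragraph{Modes.}
A \emph{label} of a token $x$ assigns a group element to every entry $(\nu,H)$ of $i$ with $x\in H$. The zero label is \emph{true} and the others are \emph{false}. A \emph{mode} $\kappa$ consists of:
\begin{itemize}[leftmargin=0.45cm,noitemsep]
\item a set $D$ of tokens, called its domain, and a label for each of them;
\item a sign $\varsigma(c',\omega,F)\in\{\pm1\}$ for every market $c'<c$, kind $\omega$, and set $F$ of tokens of $\omega$;
\item a copy number in $[n]$.
\end{itemize}
The \emph{entries for $D$} are those $(\nu,H)$ in which $H$ is the set of tokens of $\nu$ lying in $D$. The mode decodes such an entry by adding to its message the group elements that the labels of the tokens in $H$ assign to it. Let $Y_\kappa$ be the union of the decoded sets, intersected with $U$. Then $|Y_\kappa|_c\le3h/\theta^+$.

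For each item $j$ audited by $(i,g)$, each token of $j$, and each false label of that token, draw a fresh bit with the law of a mask bit. For the true label use the actual mask bit. A mode thus determines bits $e_j^\kappa$ on its domain. If $j$ lies in market $c'$, put $a_j=\mu_{c'}V_j\Theta_{c'}^5$. With $\tau_c=\tau(2-c/C)$, the \emph{score} of the mode is
\[
s_\kappa(S)=K_0-\tau_c\wt(D)+\sum_{j\in S\text{ audited by }(i,g)}a_j\sum_{F\subseteq D}\varsigma(c',\omega_j,F)\,\psi_F(e_j^\kappa),
\]
where $F$ ranges over sets of tokens of $j$. The expected sum of the $a_j$ is at most $CZh$. We take $K_0\le K$ large enough that $s_\kappa\ge1$ whenever this sum is at most $2CZh$.

\paragraph{Selectors.}
Put $\Sigma=\lceil\theta^{23}\rceil$ and $\Lambda_\sigma=n^{3^{\sigma-\Sigma-1}/2}$ for $0\le\sigma\le\Sigma+1$. Draw $\sigma$ uniformly from $[\Sigma]$. Put each item of $M_c$ in a set $Q$ with probability $\Lambda_\sigma/n$. For each mode $\kappa$, put each item of $Q$ in $Q_\kappa$ with probability $\Lambda_{\sigma-1}/\Lambda_\sigma$. These choices form the \emph{selector} of $(i,g)$.

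For a bundle $S$ write
\[
q=\theta^7|S\cap Q|_c,\qquad o_\kappa=\theta^7|S\cap Q\setminus Q_\kappa|_c,\qquad u=\theta^4|S\cap U|_c,
\]
and let $r$ be the sum of $a_j$ over the items of $S$ audited by $(i,g)$. Fix a smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\bar\chi=1-\chi$ and $\phi(x)=\max\{0,1-x/40\}^3$. Define
\begin{align*}
R_\kappa(S)&=\chi(|S|_c/\theta)\Big[\theta^{-20}\,\bar\chi(q/5)\,\chi(o_\kappa)\,s_\kappa(S)+\bar\chi(q/10)\,\chi(o_\kappa/2)\,\chi(u)\,\theta|S\cap Y_\kappa|_c\Big],\\
G_g(S)&=\frac{1-\phi(q/\theta^2)}{\theta}+\frac{1-\phi(q)\phi(u)}{\theta^2}+\frac{1-\phi((|S|_c+r)/\theta)}{\theta^2}+\max_\kappa R_\kappa(S).
\end{align*}
Finally, with $\xi_{ij}$ uniform on $[0,\rho]$, let
\[
v_i(S)=\sum_c\mu_c\sum_{j\in S\cap M_c}\big(\xi_{ij}+V_j\cdot\mathbf 1[i\text{ owns }j]\big)+\sum_gG_g(S).
\]
Set $\zeta=1/\Theta_C^+$. To obtain a finite support, we round the $\xi_{ij}$ down to multiples of $\zeta/(nC)$. This changes the value of a bundle by at most $\zeta$, and we use the unrounded noise when applying Lemma~\ref{le:blind}.

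An instance is \emph{regular} if two conditions hold. First, in each market, the number of items with any given attributes is within a factor $1\pm1/n$ of its expectation. Second, $\theta^7|Q_\kappa\cap Q_{\kappa'}|_c<1$ for any two distinct modes of the same selector.

\begin{lemma}[Submodularity]\label{le:sub}
The instance is regular whp. On a regular instance each $v_i$ is monotone and submodular, and $0\le G_g\le2/\theta_g$. Moreover, at each bundle at most one mode of $(i,g)$ has $R_\kappa\ne0$.
\end{lemma}

The proof is in Appendix~\ref{apx:sub}. On a regular instance, giving every item to its owner yields welfare at least $(1-1/n)nC$, and no allocation yields more than $2nC$.

\section{Approximation Guarantee of OSP Mechanisms}
\begin{theorem}\label{thm:main}
On the distribution above, conditioned on regularity, every deterministic OSP mechanism has expected welfare at most $3\rho nC$. Consequently, no randomized OSP mechanism has a constant ratio for submodular bidders.
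\end{theorem}

Fix a deterministic mechanism and apply Theorem~\ref{thm:menus} with $\bar V=2nC$. Let $S_i$ be the bundle of $i$, and call the last $\lceil\rho n\rceil$ bidders in the order \emph{late}. All statements about the outcome refer to regular instances. Probabilities are computed without conditioning on regularity, and a menu is defined arbitrarily when a type in $A$ is not submodular.

The number of triples $(i,A,\mathbf k)$ does not depend on the $m_c$. By a union bound, when proving that something holds whp we may fix the triple. The menu $p$ is then a fixed function of the predecessors' valuations. For the same reason we may fix sets of tokens, and signs indexed by kinds and masks.

The \emph{$c$-truncated utility} of $i$ is $v_i-p$ without the terms $G_g$ of markets after $c$. The bundle $S_i$ is $\Gamma_c$-optimal for it, where $\Gamma_c=5/\Theta_c^+$. We apply Lemma~\ref{le:blind} in market $c$ as follows. We \emph{hide} some variables, condition on all others except $i$'s noise in $M_c$, and maximize the objective over the other markets. As $\Theta_c^+$ is exponentially large in $\Theta_c$, we get the following.

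\begin{observation}\label{obs:use}
Suppose that $|f_j|\le\Theta_c^7$, that $f_j=0$ unless $i$ is a member of $j$, that this membership is not hidden, and that $\Gamma\le2\Gamma_c$. Then the bound in Lemma~\ref{le:blind} is at most $1/\theta_1$.
\end{observation}

In a fixed market, let $\alpha_i(\omega,e)$ be the number of unaudited items of $S_i$ with kind $\omega$ and mask $e$, divided by the expected number of such items in the market. Write $\alpha_i(\omega)$ for the mask that erases nothing. Feasibility and regularity give
\begin{equation}\label{eq:feas}
\sum_i\alpha_i(\omega,e)\le1+1/n\le2 .
\end{equation}
Summing over the kinds in which $i$ is a member, define
\[
\mass_c(F)=n\sum_\omega\pi(\omega)\,\big|\E_e[\alpha_i(\omega,e)\psi_F(e)]\big|,\qquad
J_c(D)=\sum_{c'<c}\sum_{F\subseteq D}\mass_{c'}(F)-\tau_c\wt(D).
\]
A kind contributes to $\mass_c(F)$ only if $F$ is a set of its tokens.

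\subsection{The Tokens Read by a Bidder}
We show that a bidder reads the tokens on which her bundle depends, and almost no token that is still secret.

\begin{lemma}[Scores]\label{le:score}
Whp the following holds for all $i$ and $g=(c,z)$. A mode with domain $D$, whose falsely labelled tokens form the set $E$, has
\[
s_\kappa(S_i)\le K_0+J_c(D\setminus E)-\tau\wt(E)+K/\theta_1.
\]
Also, for every $D$ some mode has $s_\kappa(S_i)\ge K_0+J_c(D)-K/\theta_1$.
\end{lemma}
\begin{proof}
Fix $c'<c$. For the items of $M_{c'}$ not audited by another bidder, hide whether $i$ audits them and for which pair. This affects neither the menu nor the $c'$-truncated utility. Define $\alpha'$ like $\alpha_i$, but for the items audited by $(i,g)$.

For an item of kind $\omega$ and mask $e$, let $f_j$ be $\pm\pi(\omega)$ times the difference of two normalized indicators. These indicate that it is audited by $(i,g)$ and that it is unaudited, and each is divided by the probability of that event together with $(\omega,e)$. Taking all choices of signs, Observation~\ref{obs:use} gives
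\[
n\sum_{\omega,e}\pi(\omega)\,|\alpha'(\omega,e)-\alpha_i(\omega,e)|\le1/\theta_1 .
\]
If all labels in $F$ are true, the terms of $s_\kappa$ for $(c',\omega,F)$ sum to $\varsigma\, n\pi(\omega)\E_e[\alpha'(\omega,e)\psi_F(e)]$.

It remains to bound the terms in which $F$ meets $E$. Fix $\kappa$ and hide the fresh bits of the false labels. These terms have mean zero and are independent across items, so they contribute at most $1/\theta_1$, except with probability $e^{-\Omega(m_{c'})}$. There are only $e^{O(m_c)}$ modes and $m_c\ll m_{c'}$, so this holds for all modes at once. The first claim follows. For the second, take true labels and the best signs.
\end{proof}

Call $g$ \emph{engaged} for $i$ if $q\ge10$ at $S_i$, and \emph{active} if $q\ge40$. The next lemma, proved in Appendix~\ref{apx:sel}, says that a menu can rarely stop an engaged bidder from selecting a nearly best mode.

\begin{lemma}[Selection]\label{le:sel}
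For each $i$ and $g=(c,z)$ of value $\theta$, the following fails with probability at most $3\theta^{-2}$. If $g$ is engaged and $|S_i|_c\le\theta$, then some mode $\kappa_g$ has $o_{\kappa_g}<2$ and $s_{\kappa_g}\ge\max_\kappa s_\kappa-2/\theta$ at $S_i$.
\end{lemma}

Call $i$ \emph{good} if she is not late, $|S_i|_c\le\theta_1$ for all $c$, and the conclusion of Lemma~\ref{le:sel} holds for all her engaged pairs. Since $\sum_i|S_i|_c\le n$, the expected fraction of bidders who are not good is at most $\rho+K/\theta_1$.

Fix a good $i$. For an engaged $g$, let $D_g$ be the domain of $\kappa_g$ and $E_g$ its set of falsely labelled tokens. For any other $g=(c,z)$, let $D_g$ maximize $J_c$ and let $E_g=\emptyset$. Let $\DD^c$ be the union of the $D_g$ over markets up to $c$. We write $\eta$ for any quantity of order $K/(\tau\theta_1)$.

\begin{observation}\label{obs:read}
Whp, for every good $i$ and every $g=(c,z)$:
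\begin{enumerate}[label=(\roman*),noitemsep]
\item $D_g$ is $(K/\theta_1)$-optimal for $J_c$, and $\wt(E_g)\le\eta$;
\item $\sum_{F\not\subseteq D_g}\mass_{c'}(F)\le K\tau$ for all $c'<c$;
\item $\wt(\DD^{c-1}\setminus D_g)\le\eta$.
\end{enumerate}
\end{observation}
\begin{proof}
Part (i) follows from Lemmas~\ref{le:score} and~\ref{le:sel}. For (ii), compare $D_g$ with the set of all tokens. For (iii), let $D=D_{g'}$ for a pair $g'$ in a market $c'<c$. Masses are nonnegative, so
\[
J_c(D_g\cup D)-J_c(D_g)\ \ge\ J_{c'}(D)-J_{c'}(D\cap D_g)+(\tau/C)\wt(D\setminus D_g).
\]
Now apply (i) to both pairs, and sum over $g'$.
\end{proof}

The tokens \emph{emitted} by $i$ up to market $c$ form the set
\[
\Em^c=\{P_i\}\cup\{A^\beta_{i,w}:P_w\notin D_g\text{ for some }g\text{ in a market }c'\le c\text{ of block }\beta\}.
\]
Let $\Sec^c$ contain the tokens outside $\Em^c$ that belong to $i$ or to a bidder after her.

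\begin{lemma}[Secrecy]\label{le:secret}
Whp, $\wt(\DD^{c+1}\cap\Sec^c)\le\eta$ for every good $i$ and every $c<C$.
\end{lemma}
\begin{proof}
Fix the engaged pairs and the sets $D_g$ of markets up to $c$, and let $N^c=\Sec^c\setminus\DD^c$. Modify the $c$-truncated utility as follows. For an engaged pair, maximize only over modes with domain $D_g$. For any other pair, drop the second summand of $R_\kappa$. This can only lower the objective, and it does not change it at $S_i$. The only messages of $i$ that now matter have seals inside $\DD^c\cup\Em^c$, which is disjoint from $N^c$.

We next describe the predecessors' valuations without using the masks of $N^c$. For every predecessor $s$, pair $g$ and token $x\in N^c$, shift the names of the labels of $x$ by an independent uniform label. Rename the bits and the sets $Q_\kappa$ accordingly, and add the shifts to the messages. The resulting description defines the same valuation.

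The bits of $x$ on the items audited by $(s,g)$ form an i.i.d.\ array indexed by items and labels, true label included. Arrays of different $(s,g)$ involve disjoint sets of items. So the renamed arrays, and likewise the renamed sets $Q_\kappa$, are independent of the shifts. A message of an entry with $H\cap N^c=\emptyset$ does not involve the masks of $N^c$, as no token of $N^c$ belongs to a predecessor. Every other message is offset by a coordinate of a shift that is used for no other entry. Given the renamed arrays and the remaining data, the original message depends only on the shifts of later markets. Revealing the shifts from the last market backwards shows that all these offset messages are uniform and independent.

Hence we may condition on this description and on $i$'s modified objective, while the mask bits of $N^c$ on the unaudited items of $M_c$ remain independent with their original law. Hide these bits. If $F$ meets $N^c$ then $\psi_F(e_j)$ has mean zero. Observation~\ref{obs:use}, over all choices of signs, gives
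\[
\sum_{F\cap N^c\ne\emptyset}\mass_c(F)\le1/\theta_1 .
\]
The sets $N^c$ decrease with $c$. So for $g$ in market $c+1$, removing $N^c$ from $D_g$ loses mass at most $K/\theta_1$, and Observation~\ref{obs:read}(i) yields $\wt(D_g\cap N^c)\le\eta$. The same holds for $c=0$, where there is no mass. Finally, a token of $\Sec^c$ that first enters some $D_g$ in market $c'+1\le c+1$ lies in $N^{c'}$. Summing over $g$ completes the proof.
\end{proof}

For a fixed market $c<C$, write $D_i^+=\DD^{c+1}\cup\Em^c$. A good bidder is \emph{steady} in $c$ if $c<C$ and the following hold.
\begin{enumerate}[label=(S\arabic*),noitemsep]
\item For each $g$ in market $c$, the tokens $P_s,A_{s,w}$ of $D_i^+\setminus D_g$ with $s\ne i$ have weight at most $2\varepsilon$.
\item At most $2\varepsilon n$ bidders $w$ have both $P_w$ and $A_{i,w}$ in $D_i^+$.
\item At most $\varepsilon n$ bidders $w$ come after $i$ and have $P_w\in D_i^+$.
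\end{enumerate}

\begin{observation}\label{obs:steady}
Whp, each good bidder is steady in all but a $13\varepsilon$ fraction of the markets.
\end{observation}
\begin{proof}
Discard the last market of each block. Discard each block during which the weight of the tokens $P_s$ in $\DD^c$ grows by more than $\varepsilon$; there are at most $2/\varepsilon$ such blocks. Also discard $c$ if the tokens $P_s$ and $A_{s,w}$ in $\DD^{c+1}\setminus\DD^{c-1}$ weigh more than $\varepsilon$. Their total weight is at most $5$, so this happens at most $10/\varepsilon$ times per block.

In the remaining markets, (S1) follows from Observation~\ref{obs:read}(iii), and (S3) from Lemma~\ref{le:secret}. A bidder $w$ counted in (S2) either has $A_{i,w}\in\DD^{c+1}\cap\Sec^c$, or has $P_w\in\DD^{c+1}\setminus D_g$ for some $g$ of the same block. The first case has weight at most $\eta$ and the second at most $\varepsilon+\eta$.
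\end{proof}

\subsection{Owned Items vs Listed Items}
We now show that a menu cannot sell a bidder her own items without also selling her the items that her entries list.

Fix a bidder $i$ who is not late, and a pair $g=(c,z)$ of value $\theta$. The \emph{view} of an item of $M_c$ records the following. For each predecessor at each level, and for $i$ at each level other than $z$, it records whether that bidder is a member, whether she is the owner, and which of her entries list the item. If a predecessor audits the item, it records all attributes.

The views, together with the randomness outside the items of $M_c$, determine the menu. They also determine the $c$-truncated utility, except for $G_g$ and the value of the items owned by $i$ at level $z$. Given the views, the items remain independent.

Call an item \emph{known} if a predecessor audits it or lists it at level $z$. The known items with $i$ as a member of level $z$ have measure $|\cdot|_c$ at most $K\theta^{-5}$. For any other item, the view does not depend on which non-predecessors are members of level $z$. There are at least $\rho n$ of them, so
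\begin{equation}\label{eq:post}
\Pr[\,i\text{ is a member of level }z\mid\text{view}\,]\le K/n .
\end{equation}

The following lemma is proved in Appendix~\ref{apx:act}.

\begin{lemma}[Activation]\label{le:act}
Whp, if $i$ is not late and $g$ is not active for her, then the items of $S_i$ that she owns at $g$ contribute at most $2\theta_g^{-1/2}$ to $v_i(S_i)$.
\end{lemma}

\begin{definition}[Twins]
Let $i$ be good and $c<C$. Kinds $\omega,\omega'$ are \emph{twins for $i$} if they have the same witnesses and the same set of members at each level, and the following hold.
\begin{itemize}[leftmargin=0.45cm,noitemsep]
\item Bidder $i$ owns $\omega$, and $g=(c,z_*(\omega))$ is active for her.
\item The owner of $\omega'$ is late, and an unerased item of kind $\omega'$ is listed at $g$ by an entry of $i$ for $D_g$.
\item If exactly the tokens outside $D_i^+$ are erased, items of the two kinds are listed by the same entries of the predecessors of $i$.
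\end{itemize}
\end{definition}

\begin{lemma}[Twins Are Sold Together]\label{le:twin}
Whp, for every good $i$ and $c<C$ there is a function $\err_i\ge0$ with $n\sum_\omega\pi(\omega)\err_i(\omega)\le K\tau$ such that all twins for $i$ satisfy
\[
\alpha_i(\omega)\le\alpha_i(\omega')+\err_i(\omega)+\err_i(\omega').
\]
\end{lemma}
\begin{proof}
Fix an active $g=(c,z)$ of value $\theta$. Let $O$ be the set of items owned by $i$ at level $z$.

\emph{The cutoff $\chi(u)$ is harmless.} Let $\Psi_0$ be the $c$-truncated utility without the term $\max_\kappa R_\kappa$ of $g$, restricted to bundles with $q\ge40$ and $|S|_c\le\theta$. On these bundles $\phi(q)=0$, so $\Psi_0$ depends on the items of $M_c$ only through their views and $O$. Hide everything else about these items. For an item that is not known, let $f_j$ be $\mathbf 1[j\in U]$ minus its conditional mean, which is at most $K/n$ by \eqref{eq:post}. By Lemma~\ref{le:blind}, whp every $K\theta^{-20}$-optimal bundle for $\Psi_0$ has
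\[
|S\cap U|_c\le K\theta^{-10}+K\theta/n+K\theta^{-5}\le\theta^{-4},
\]
that is, $\chi(u)=1$. As $R_\kappa\le K\theta^{-20}$, this applies to $S_i$.

\emph{Owned and listed items enter the objective in the same way.} Fix $D_g$ and $E_g$. Define
\[
\Psi(S)=\Psi_0(S)+\max_\kappa\big\{\theta^{-20}\chi(o_\kappa)s_\kappa(S)+\theta|S\cap Y_\kappa|_c\big\},
\]
where the maximum is over modes with domain $D_g$, falsely labelled set $E_g$, and $o_\kappa\le2$. At $S_i$ this equals the truncated utility. A maximizer of $\Psi$ is therefore $K\theta^{-20}$-optimal for $\Psi_0$. It has $\chi(u)=1$, so its $\Psi$-value is at most its truncated utility. Hence $S_i$ is $\Gamma_c$-optimal for $\Psi$.

Call a crew \emph{spoiled} if one of its tokens is in $E_g$. Let $Y$ be the set of items listed by the entries of $i$ for $D_g$ with unspoiled crews. These entries are decoded correctly, and every item of $O\cup Y$ adds the same value $\mu_c\theta$. So $\Psi$ depends on an item only through its \emph{extended view}. This consists of its view, whether $i$ is a member of level $z$, whether the item is in $O\cup Y$, and which entries of $i$ with spoiled crews list it.

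Hide everything else about the items. For an extended view $y$, let $\bar\alpha(y)$ be the number of items of $S_i$ with that view, divided by the expected number in the market. Let $y(\omega,e)$ be the extended view of an unaudited item with kind $\omega$ and mask $e$. We argue as in Lemma~\ref{le:score}, with $f_j$ a signed sum of normalized indicators of the pairs $(\omega,e)$, minus its conditional mean. Observation~\ref{obs:use} gives
\begin{equation}\label{eq:view}
n\sum_{\omega,e}\pi(\omega)\,|\alpha_i(\omega,e)-\bar\alpha(y(\omega,e))|\le1/\theta_1,
\end{equation}
where the sum is over the kinds with $i$ a member of level $z$.

\emph{Unread tokens can be erased.} Let $e^*$ erase exactly the tokens outside $D_i^+$. In the basis $\psi_F$, the difference $\alpha_i(\omega)-\alpha_i(\omega,e^*)$ involves only sets $F\not\subseteq D_i^+$. So Observation~\ref{obs:read}(ii), applied to a pair in market $c+1$, gives
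\begin{equation}\label{eq:erase}
n\sum_\omega\pi(\omega)\,|\alpha_i(\omega)-\alpha_i(\omega,e^*)|\le K\tau .
\end{equation}
For a kind with $i$ a member of level $z$, let $\err_i(\omega)=|\alpha_i(\omega)-\bar\alpha(y(\omega,e^*))|$ if the crew of level $z$ is unspoiled, and $\err_i(\omega)=2$ if it is spoiled. Do this for each active level, and put $\err_i=0$ elsewhere. The spoiled kinds have $\pi$-measure at most $K\wt(E_g)/n$. The bound on $\err_i$ thus follows from \eqref{eq:view}, \eqref{eq:erase} and Observation~\ref{obs:read}(i).

Finally, the seals of the entries of $i$ for $D_g$ lie in $D_i^+$. Hence unspoiled twins have the same extended view under $e^*$, and the claimed inequality follows.
\end{proof}

\subsection{The Mechanism Runs out of Hints}
Fix a regular instance on which all the whp statements hold, and a market $c<C$. What follows is deterministic; probabilities refer to a kind drawn from $\pi$.

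\begin{definition}[Fresh, Poor, Rich]
A bidder $s$ is \emph{fresh} for a steady bidder $i$ if fewer than $\delta n$ bidders $w$ have both of $P_w,A_{s,w}$ in $D_i^+$, and fewer than $\delta n$ have neither. Bidder $i$ is \emph{poor} if fewer than $n/b^2$ bidders are fresh for her, and \emph{rich} otherwise.
\end{definition}

The \emph{share} of a set of steady bidders is the sum of $\pi(\omega)\alpha_i(\omega)$, over the bidders $i$ in the set and the kinds $\omega$ owned by $i$ whose top level is active for her. Poor bidders have a small share because serving them would give away too many items of others.

\begin{lemma}\label{le:poor}
The poor bidders have share at most $b^{-1/10}$.
\end{lemma}
\begin{proof}
Fix a poor $i$ and draw $\omega$ conditioned on $i$ being its owner. Let $g=(c,z_*)$, and let $k$ be the number of other guards of the top level that $D_g$ exposes. Put $t=z_*-z_k$. Call $\omega$ \emph{typical} if the following hold.
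\begin{enumerate}[label=(\alph*),noitemsep]
\item No flip is set, and $d_k+t\le b^{2(b+1-k)}$.
\item The set $D_i^+$ does not expose $i$, and it exposes the same other guards of the top level as $D_g$. Every other guard $s$ of that level is exposed by $D_i^+$, or has a witness $w$ with $P_w,A_{s,w}\notin D_i^+$.
\item The index $k$ is not live. For every live $k'>k$, the set $D_i^+$ exposes fewer than $k'$ guards in each of the levels $z_{k'}$ and $z_{k'}+t$.
\item At least $\rho b/2$ guards of level $z_*+t$ are late.
\end{enumerate}
For each fixed $k$, the second part of (a) fails with probability at most $3/b^2$. So (a) fails with probability at most $4/b$.

Some guard of the top level is fresh with probability at most $2/b$. By (S1), (S2) and the definition of freshness, (b) fails for another reason with probability $O(b\ell\varepsilon+be^{-\delta\ell/2})$.

Given the digits and the witnesses, the guards of each level are a uniform sample of the bidders. Over all values of $k$, at most $(b+2)^2$ levels are relevant. By Hoeffding's inequality, except with probability $1/b$, (d) holds and the numbers of exposed guards in these levels differ by at most $2b^{0.6}$. Liveness is independent of $k$, and some index in $[k,k+2b^{0.6}]$ is live with probability at most $3b^{-0.15}$. Altogether $\omega$ is typical with probability at least $1-4b^{-0.15}$.

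Take a typical $\omega$ whose top level is active. Increase $d_k$ by $t$, make $k$ live, and choose an owner position that holds a late guard of the new top level. We claim that the resulting kind $\omega'$ is a twin of $\omega$ for $i$.

The old top level is now $z_k$, so the entry of $i$ for $D_g$ lists $\omega'$. Erase the tokens outside $D_i^+$. Indices below $k$ behave identically in the two kinds. By (a) and (c), higher indices list neither kind, and index $k$ does not list $\omega$. Now consider another guard $s$ at index $k$ of $\omega'$, and an entry of $s$ whose seal lies in $D_i^+$. The seal contains $P_w$ or $A_{s,w}$ for every witness $w$. By (b), $s$ is one of the $k$ exposed guards. So the entry exposes at most $k-1$ other guards and does not list $\omega'$. This proves the claim.

Each such $\omega$ has at least $\rho b/2$ twins $\omega'$, each with $\pi(\omega')\ge b^{-3/4}\pi(\omega)$. The pair $(\omega',i)$ determines $\omega$. We sum Lemma~\ref{le:twin} over all of them and all poor $i$, and apply \eqref{eq:feas} to the kinds $\omega'$. The share is then at most
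\[
8b^{-0.15}+\frac{4}{\rho b^{1/4}}+K\tau\le b^{-1/10}.\qedhere
\]
\end{proof}

Rich bidders have a small share because feasibility would force them to read each other's tokens.

\begin{lemma}\label{le:rich}
The rich bidders have share at most $b^{-1/2}$.
\end{lemma}
\begin{proof}
Draw $\omega$ from $\pi$ and an independent uniform bidder $s$, and let $g=(c,z_*)$. For distinct steady members $i',i$ of the top level, write $i'\to i$ if $D_i^+$ contains the seal of the entry of $i'$ that has this crew and is for her own set $D_g$.

We first show that, for two fixed positions in the crew,
\begin{equation}\label{eq:edge}
\Pr[\,i'\to i\text{ and }s\text{ is fresh for both}\,]\le8\delta .
\end{equation}
Let $X=\{w:P_w\in D_i^+\}$. If $i'\to i$ then $i'\in X$. With probability at most $6\delta$, bidder $i'$ is in $X$ and fewer than $5\delta n$ bidders of $X$ come after her. Otherwise, let $s$ be fresh for both and consider these later bidders $w\in X$.
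\begin{itemize}[leftmargin=0.45cm,noitemsep]
\item By (S3), at most $\delta n$ of them have $P_w\in D_{i'}^+$.
\item By freshness for $i'$, fewer than $\delta n$ have $P_w,A_{s,w}\notin D_{i'}^+$.
\item By freshness for $i$, fewer than $\delta n$ have $A_{s,w}\in D_i^+$.
\end{itemize}
So at least $2\delta n$ tokens $A_{s,w}$ lie in $D_{i'}^+\setminus D_i^+$. If fewer than $\delta n$ bidders $s$ are fresh for both, this case has probability at most $\delta$. If not, then by (S1) at least $\delta^2n^2$ such tokens lie in the set $D_g$ of $i'$ and outside $D_i^+$. The relation $i'\to i$ requires every pair of witnesses to miss them, which has probability at most $\delta$ because $\ell$ is large. This proves \eqref{eq:edge}.

Call $\omega$ \emph{plain} if no flip is set, $d_b<b^2$, and level $z_*+1$ has a late guard. This fails with probability at most $3/b$. For a member $i$ of the top level, let $\omega^i$ be obtained by exchanging her with the owner. Let $I_s$ be the set of steady members of the top level for whom $g$ is active and $s$ is fresh.

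Suppose that $\omega$ is plain and that no two bidders of $I_s$ are related by $\to$. Increase $d_b$ by one, make a late guard of the new top level the owner, and for each $i\in I_s$ set the flip of her entry for $D_g$. Call the result $\omega'$. For each $i\in I_s$, the kinds $\omega^i$ and $\omega'$ are twins. Indeed, indices below $b$ are unchanged, and every other flipped entry has a token outside $D_i^+$ in its seal. By Lemma~\ref{le:twin} and \eqref{eq:feas},
\[
\sum_{i\in I_s}\alpha_i(\omega^i)\le2+\sum_{i\in I_s}\big(\err_i(\omega^i)+\err_i(\omega')\big).
\]
Each $\omega'$ arises from at most $K$ kinds $\omega$, all with $\pi(\omega)\le K\pi(\omega')$. So the error terms have expectation at most $K\tau$. When two bidders of $I_s$ are related, we bound the left side by $2h$. By \eqref{eq:edge}, this happens with probability at most $8\delta h^2$.

A rich member for whom $g$ is active lies in $I_s$ with probability at least $b^{-2}$ over $s$. Moreover, exchanging a fixed position with the owner preserves $\pi$. Hence the share of the rich bidders is at most
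\[
\frac{b^2}{h}\big(2+16\delta h^3+K\tau\big)+\frac6b\le b^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In any allocation the noise contributes at most $\rho nC$, and the terms $G_g$ contribute at most $n$. It remains to bound the value of the items that go to their owners.

In one market, the items that are audited or have an erased token are worth at most $2n/b$ in total. A bidder who is not steady owns value at most $1+1/n$. By Lemma~\ref{le:act}, the inactive levels of steady bidders contribute at most $Kn\theta_1^{-1/2}$. What is left is at most $n$ times the share of the steady bidders, hence at most $2nb^{-1/10}$ by Lemmas~\ref{le:poor} and~\ref{le:rich}.

By Observation~\ref{obs:steady}, the expected fraction of pairs $(i,c)$ with $i$ not steady in $c$ is at most $\rho+13\varepsilon+K/\theta_1$. The whp statements fail with vanishing probability. So the expected welfare is at most $3\rho nC$.

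The optimum is always at least $(1-1/n)nC$, and the distribution has finite support. Averaging over the support of a randomized mechanism, we find a profile on which its ratio is at least $1/(4\rho)$. As $\rho$ was arbitrary, the theorem follows.
\end{proof}

\subsection{Online Mechanisms}\label{sec:online}
In an online mechanism each bidder reports once and immediately receives her final option. If such a mechanism is truthful, then it is OSP. In the secretary model, bidders arrive in random order. In the prophet model with $k$ samples, valuations come from unknown independent distributions and the mechanism sees $k$ samples of each. D\"utting et al.\ \cite{DKLRS} ask how many samples a truthful constant-competitive mechanism needs, and $O(\log\log m)$ are enough \cite{RuS}.

\begin{corollary}
For submodular bidders, no universally truthful online mechanism is constant-competitive in the secretary model, or in the prophet model with a constant number of samples.
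\end{corollary}
\begin{proof}
The first claim is immediate from Theorem~\ref{thm:main}. For the second, suppose that $k$ samples give ratio $a$. Let $x=1/(4ka)$, and let the distribution of bidder $i$ be $v_i$ with probability $x$ and zero otherwise.

An OSP mechanism can simulate this setting by tossing the coins itself. It first asks the bidders who appear in a sample for their valuations, and gives them nothing. It then runs the online mechanism, playing the part of these bidders and of the zero valuations.

On a regular instance the simulated expected welfare is at least $x(1-1/n)nC/a$. The part lost on bidders who also appear in a sample is at most $(kx^2(1+1/n)+2\rho)nC$. At least $(x/(2a)-2\rho)nC$ remains, which contradicts Theorem~\ref{thm:main} for small $\rho$.
\end{proof}

\section{Conclusions}
The link between OSP and greedy algorithms remains useful beyond single-parameter agents. For submodular bidders it reduces OSP mechanisms to sequences of menus, and we have shown that these cannot guarantee a constant fraction of the optimal welfare. The obstacle is informational, since our mechanisms may be arbitrarily complex.

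Several questions remain. Our lower bound grows extremely slowly, and the true ratio could be as large as $\log\log m$. It would also be interesting to locate the boundary between the classes that admit a constant, such as additive and unit-demand valuations, and those that do not. Gross substitutes and coverage valuations are natural candidates. Finally, our proof uses the absence of negative transfers, and it does not cover mechanisms whose incentives hold only in expectation.

\appendix
\section{Postponed proofs}
\subsection{Proof of Lemma~\ref{le:sub}}\label{apx:sub}
\begin{proof}
The first regularity condition follows from Chernoff bounds. It implies that no entry lists more than $L$ items, that $r\le K$, and that $1\le s_\kappa\le K$.

For the second condition we count the modes of $(i,g)$. The group has order $\exp(O(KL\log n))$. There are at most $KT/n$ entries, and each occurs in the labels of at most $K$ tokens. The number of domains, signs and copies does not depend on $m_c$. So the logarithm of the number of modes is at most $Km_c\log n/(n\theta^+)$.

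An item lies in two given sets $Q_\kappa,Q_{\kappa'}$ with probability $1/(n\Lambda_{\sigma-1})$. These sets thus violate the condition with probability at most
\[
(e\theta^7/\Lambda_0)^{\theta^{-7}m_c/n}\le\exp\big(-\theta^{-7}3^{-\Sigma-2}m_c\log n/n\big).
\]
Since $1/\theta^+$ is much smaller than $\theta^{-7}3^{-\Sigma-2}$, a union bound applies.

Now extend $G_g$ to fractional bundles, by extending $|S|_c,q,o_\kappa,u,r,s_\kappa$ and $|S\cap Y_\kappa|_c$ affinely. On the closed support of $R_\kappa$, either $q\ge5$ and $o_\kappa\le2$, or $q\ge10$ and $o_\kappa\le4$. A point in two supports would have $q-o_\kappa-o_{\kappa'}\ge1$, contrary to regularity. So the supports are disjoint, $G_g$ is twice continuously differentiable, and it suffices to check the signs of its derivatives with a single $R_\kappa$ present.

The first three summands of $G_g$ have nonnegative first derivatives and nonpositive second derivatives. Give item $j$ size $x_j=\mu_c$ if $j\in M_c$, and size $x_j=a_j$ if it is audited by $(i,g)$. There are two sorts of terms in $\partial_j\partial_{j'}R_\kappa$.

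If no derivative falls on $|S\cap Y_\kappa|_c$, the term is at most $K\theta^{-6}x_jx_{j'}$ in absolute value, and it vanishes unless $|S|_c\le2\theta$. In that region the third summand contributes at most $-\theta^{-4}x_jx_{j'}/K$.

If one derivative falls on $|S\cap Y_\kappa|_c$, the term is nonpositive unless the other falls on $\bar\chi(q/10)$. In that case one item is in $U$, the other is in $Q$, $q\le20$ and $u\le2$. The term is at most $K\theta^8\mu_c^2$, while the second summand contributes at most $-\theta^9\mu_c^2/K$.

So all second derivatives of $G_g$ are nonpositive. Similarly, $\partial_jR_\kappa\ge-K\theta^{-13}x_j$, and where $R_\kappa$ is present the third summand has derivative at least $\theta^{-3}x_j/K$. Hence $G_g$ is monotone and submodular. Finally $G_g(\emptyset)=0$ and $G_g\le\theta^{-1}+2\theta^{-2}+K\theta^{-20}\le2/\theta$.
\end{proof}

\subsection{Proof of Lemma~\ref{le:sel}}\label{apx:sel}
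\begin{proof}
Condition on everything except the selector of $(i,g)$, and assume that this part of the instance is regular. This fixes $v_{-i}$, and hence the menu from which $i$ gets a best option.

Let $W_\sigma$ be her best utility at scale $\sigma$. Let $W_\sigma^\circ\ge W_\sigma$ be the best utility when every $o_\kappa$ is replaced by $0$, which depends only on $Q$. All these quantities lie in a fixed interval of length $1$. We claim that
\begin{equation}\label{eq:shift}
\E W_{\sigma+1}\ge\E W_\sigma^\circ-o(1)\qquad\text{as }n\to\infty.
\end{equation}

Draw the set $Q'$ of scale $\sigma+1$, and obtain $Q$ by keeping each of its items with probability $\Lambda_\sigma/\Lambda_{\sigma+1}$. Then $Q$ has the law of scale $\sigma$. Given $Q'$, it also has the law of each $Q_\kappa$ at scale $\sigma+1$. Let $w_\kappa(X)$ be the best utility at scale $\sigma+1$ when only mode $\kappa$ is used and $Q_\kappa=X$. It does not depend on the copy number.

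Choose a bundle $S$ and a mode $\kappa$ attaining $W_\sigma^\circ$, as a function of $Q$. If $|S|_c\ge2\theta$, then $R_\kappa(S)=0$ and enlarging $Q$ to $Q'$ only helps. Otherwise $\E[\,|S\cap Q'\setminus Q|_c\mid Q]\le2\theta/\sqrt n$, and $G_g$ is Lipschitz in $q$ and $o_\kappa$. Hence $\E\max_\kappa w_\kappa(Q)\ge\E W_\sigma^\circ-o(1)$.

Fix $Q'$ and a threshold $y$, and let $x=\Pr[\max_\kappa w_\kappa(Q)>y]$. The probabilities $\Pr[w_\kappa(Q)>y]$, summed over one copy of each mode, are at least $x$. The actual sets $Q_\kappa$ are independent, and each mode has $n$ copies. Therefore
\[
\Pr[W_{\sigma+1}>y]\ge1-e^{-nx}\ge x-e^{-n}.
\]
Integrating over $y$ proves \eqref{eq:shift}.

Averaging \eqref{eq:shift} over $\sigma\in[\Sigma]$ and telescoping gives $\E[W_\sigma^\circ-W_\sigma]\le2\theta^{-23}$. By Markov's inequality, the difference is at most $\theta^{-21}$ except with probability $2\theta^{-2}$. In that case, replacing the $o_\kappa$ by $0$ raises the value of $S_i$ by at most $\theta^{-21}$. The second summand of $R_\kappa$ is also at most $\theta^{-21}$. So if $q\ge10$ and $|S_i|_c\le\theta$, the mode attaining $\max_\kappa R_\kappa(S_i)$ satisfies
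\[
\chi(o_\kappa)s_\kappa\ge\max_{\kappa'}s_{\kappa'}-2/\theta>0 .
\]
It has both required properties.
\end{proof}

\subsection{Proof of Lemma~\ref{le:act}}\label{apx:act}
\begin{proof}
Write $g=(c,z)$ and $\theta=\theta_g$. Condition on the views and on all randomness outside the items of $M_c$, except the selector of $(i,g)$. Let $O$ be the set of items that $i$ owns at level $z$ and that are not known. By \eqref{eq:post}, items belong to $O$ independently, each with probability at most $K/n$. The known items that she owns at this level contribute at most $K\theta^{-5}$.

Let $\Psi_O$ be the $c$-truncated utility without $G_g$. It depends on the remaining randomness only through the term $\theta|S\cap O|_c$. Put
\[
\Phi(O)=\max_S\Psi_O(S),\qquad\Phi^+(O)=\max_S\{\Psi_O(S)+|S\cap O|_c/10\}.
\]

Let $X$ contain each item with probability $\theta^{-3}$. Obtain $\tilde O$ from $O$ by resampling membership on $X$. Then $\tilde O$ has the law of $O$ and is independent of $X$. Given $O$, items lie in $\tilde O\cap X$ independently, with probability at most $K/n\le\Lambda_\sigma/n$. So we can couple the selector, keeping it independent of $O$, so that $Q\supseteq\tilde O\cap X$.

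Let $\tilde S$ attain $\Phi^+(\tilde O)$, chosen as a function of $\tilde O$. By the inequalities of McDiarmid and Hoeffding, the following hold whp.
\begin{itemize}[leftmargin=0.45cm,noitemsep]
\item Each of $\Phi$ and $\Phi^+$ differs by at most $\theta^{-3}$ between $O$ and $\tilde O$.
\item $\theta|\tilde O|_c\le2$, and $|\Psi_O-\Psi_{\tilde O}|\le4\theta^{-3}$ on all offered bundles.
\item $|\tilde S\cap\tilde O\cap X|_c\ge\theta^{-3}|\tilde S\cap\tilde O|_c-\theta^{-6}$.
\end{itemize}

Suppose that $q<40$ at $S_i$ and that $\theta|S_i\cap O|_c\ge\theta^{-1/2}$. The first assumption gives $G_g(S_i)\le3\theta^{-2}$, so $S_i$ is $4\theta^{-2}$-optimal for $\Psi_O$. The second then gives
\[
\Phi^+(O)-\Phi(O)\ge\theta^{-3/2}/10-4\theta^{-2}.
\]
The same holds for $\tilde O$, up to $2\theta^{-3}$. Hence $|\tilde S\cap\tilde O|_c\ge\theta^{-3/2}/2$, and so $|\tilde S\cap Q|_c\ge40\theta^{-5}$. The first summand of $G_g(\tilde S)$ therefore equals $1/\theta$.

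On the other hand, $\Psi_O(\tilde S)\ge\Phi(O)-1/(4\theta)$. The truncated utility of $\tilde S$ is thus at least $\Phi(O)+3/(4\theta)$, while that of $S_i$ is at most $\Phi(O)+3\theta^{-2}$. This contradicts the $\Gamma_c$-optimality of $S_i$.
\end{proof}

\section{Further Related Work}\label{apx:rel}
For binary allocation problems, OSP is closely tied to the clock auctions of Milgrom and Segal \cite{MS}, see \cite{Li,FPV}. Afshinmehr et al.\ \cite{Afs} recently proved that randomized clock auctions have ratio $\Theta(\log n/\log\log n)$ under downward-closed constraints, and extended the lower bound to OSP. Their hardness comes from the feasibility constraint, and it does not apply to combinatorial auctions with submodular bidders. For several heterogeneous items, the first impossibility result concerned exact welfare maximization \cite{BG}. It was strengthened to approximation in \cite{Ron}.

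The best universally truthful mechanisms for submodular bidders with polynomial communication \cite{AKS,RuS} sample some bidders and post prices to the others. Theorem~\ref{thm:main} shows that this approach cannot reach a constant, even with adaptive bundle prices and full knowledge of the sampled valuations. For unit-demand bidders, Reiffenh\"auser \cite{Rei} gives a truthful secretary mechanism with ratio $e$. Without incentives, submodular bidders admit constant ratios in the secretary model \cite{KRTV} and from a single sample \cite{DKLRS}. Section~\ref{sec:online} thus separates truthful from non-truthful algorithms in both models.

\begin{thebibliography}{99}
\bibitem{Afs} M.~Afshinmehr, J.~Ascher, A.~Ashuri, V.~Gkatzelis, P.~Mahmoudkhan, A.~Rubinstein, and D.~Schoepflin. Tight approximation bounds for clock auctions. arXiv:2612.15114, 2026.
\bibitem{AKS} S.~Assadi, T.~Kesselheim, and S.~Singla. Improved truthful mechanisms for subadditive combinatorial auctions: Breaking the logarithmic barrier. In \emph{SODA}, 2021.
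\bibitem{BG} S.~Bade and Y.~A. Gonczarowski. Gibbard-Satterthwaite success stories and obvious strategyproofness. In \emph{EC}, 2017.
\bibitem{DV} S.~Dughmi and J.~Vondr\'ak. Limitations of randomized mechanisms for combinatorial auctions. In \emph{FOCS}, 2011.
\bibitem{DKLRS} P.~D\"utting, T.~Kesselheim, B.~Lucier, R.~Reiffenh\"auser, and S.~Singla. Online combinatorial allocations and auctions with few samples. In \emph{FOCS}, 2024.
\bibitem{FPV} D.~Ferraioli, P.~Penna, and C.~Ventre. Two-way greedy: Algorithms for imperfect rationality. In \emph{WINE}, 2021. Preprint on arXiv, 2020.
\bibitem{GST} N.~Gravin, E.~Sun, and Z.~G. Tang. Online ordinal problems: Optimality of comparison-based algorithms and their cardinal complexity. In \emph{FOCS}, 2023.
\bibitem{HU} M.~Hardt and J.~Ullman. Preventing false discovery in interactive data analysis is hard. In \emph{FOCS}, 2014.
\bibitem{KRTV} T.~Kesselheim, K.~Radke, A.~T\"onnis, and B.~V\"ocking. An optimal online algorithm for weighted bipartite matching and extensions to combinatorial auctions. In \emph{ESA}, 2013.
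\bibitem{Li} S.~Li. Obviously strategy-proof mechanisms. \emph{American Economic Review}, 107(11):3257--3287, 2017.
\bibitem{Mac} A.~Mackenzie. A revelation principle for obviously strategy-proof implementation. \emph{Games and Economic Behavior}, 2020.
\bibitem{MS} P.~Milgrom and I.~Segal. Clock auctions and radio spectrum reallocation. \emph{Journal of Political Economy}, 2020.
\bibitem{MSV} V.~Mirrokni, M.~Schapira, and J.~Vondr\'ak. Tight information-theoretic lower bounds for welfare maximization in combinatorial auctions. In \emph{EC}, 2008.
\bibitem{PT} M.~Pycia and P.~Troyan. A theory of simplicity in games and mechanism design. \emph{Econometrica}, 2023.
\bibitem{Rei} R.~Reiffenh\"auser. An optimal truthful mechanism for the online weighted bipartite matching problem. In \emph{SODA}, 2019.
\bibitem{Ron} S.~Ron. Impossibilities for obviously strategy-proof mechanisms. In \emph{SODA}, 2024.
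\bibitem{RS} S.~Ron and D.~Schoepflin. On the power of randomization for obviously strategy-proof mechanisms. arXiv:2502.11148, 2025.
\bibitem{RuS} A.~Rubinstein and S.~Singla. Improved combinatorial auctions with and without samples. arXiv:2610.17517, 2026.
\bibitem{SU} T.~Steinke and J.~Ullman. Interactive fingerprinting codes and the hardness of preventing false discovery. In \emph{COLT}, 2015.
\end{thebibliography}
\end{document}
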